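\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmnonnum}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand\ZZ{\mathbb Z}
\newcommand\RR{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\al{\alpha}
\newcommand\be{\beta}
\newcommand\ga{\gamma}
\newcommand\la{\lambda}
\newcommand\te{\theta}
\newcommand\De{\Delta}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cV{\mathcal V}
\newcommand\cZ{\mathcal Z}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}

\title[Khinchin Theorem for i.e.t.s without monotonicity]{Khinchin Theorem for interval exchange transformations without monotonicity}
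\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marchese extended Khinchin Theorem to interval exchange transformations (i.e.t.s), under monotonicity assumptions on the approximating sequence $\varphi$. We treat arbitrary $\varphi$ in genus at least two. Almost every i.e.t.\ is mod\,$\varphi$-Liouville if $\sum\min\{\varphi(n),1/n\}$ diverges, and almost none is if this series converges. In contrast with rotations, no arithmetic weight appears. We also show that, without monotonicity, the convergent half of Marchese's theorem holds for reduced triples and fails for general ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The recurrence of a circle rotation with angle $\te$ is measured by the solutions of $|q\te-p|<\varphi(q)$. By Khinchin Theorem, for almost every $\te$ their number is finite if $\sum\varphi(q)$ converges, and infinite if the series diverges and $\varphi$ is decreasing. Duffin and Schaeffer \cite{DS} showed that monotonicity is needed in the second statement, and conjectured what should replace it. Their conjecture was proved by Vaaler \cite{Va} for $\varphi(q)=O(1/q)$, and in general in \cite{KM}. Below $\phi$ is Euler's function.

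\begin{thmnonnum}[Koukoulopoulos--Maynard]
Let $\varphi$ be any non-negative sequence. The inequality $|q\te-p|<\varphi(q)$ has infinitely many coprime solutions for almost no $\te$ or for almost every $\te$, according as $\sum\varphi(q)\phi(q)/q$ converges or diverges.
\end{thmnonnum}

We solve the corresponding problem for interval exchanges of higher genus.

\subsection*{Interval exchange transformations}

We keep the notation of \cite{Ma}. Let $\cA$ be an alphabet with $d\geq2$ letters. An i.e.t.\ $T=(\pi,\la)$ is given by lengths $\la\in\RR_+^{\cA}$ and two bijections $\pi^t,\pi^b:\cA\to\{1,\dots,d\}$, the top and bottom \emph{rows}. It acts on $(0,\|\la\|)$, where $\|\la\|=\sum|\la_\xi|$, translating $I^t_\xi=(u^t_\xi,u^t_\xi+\la_\xi)$ onto $I^b_\xi=(u^b_\xi,u^b_\xi+\la_\xi)$, where
$$
u^t_\xi=\sum_{\pi^t(\zeta)<\pi^t(\xi)}\la_\zeta,\qquad u^b_\xi=\sum_{\pi^b(\zeta)<\pi^b(\xi)}\la_\zeta .
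$$
The non-zero points $u^t_\xi,u^b_\xi$ are the \emph{singularities}. We always take $\pi$ \emph{admissible}, meaning that no proper non-empty set of letters is an initial segment of both rows. The set of i.e.t.s with datum $\pi$ is denoted $\De_\pi$ and carries Lebesgue measure. The formula $(\Omega_\pi\la)_\xi=u^b_\xi-u^t_\xi$ defines an antisymmetric matrix $\Omega_\pi$. Its rank is $2g$, where $g$ is the \emph{genus} of $\pi$.

\subsubsection*{Khinchin type condition}

A \emph{pair} will always mean $(\be,\al)$ with $\pi^b(\be)>1$ and $\pi^t(\al)>1$. A triple $(\be,\al,n)$ is a \emph{connection} if $T^nu^b_\be=u^t_\al$. Otherwise let $J$ be the open interval between these two points. The triple is \emph{reduced} if none of $J,T^{-1}J,\dots,T^{-n}J$ contains a singularity. Given a sequence $\varphi\geq0$, consider the inequality
\begin{equation}\label{eqK}
|T^nu^b_\be-u^t_\al|<\varphi(n).
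\end{equation}
One calls $T$ \emph{mod\,$\varphi$-Diophantine} if only finitely many triples satisfy \eqref{eqK}. One calls it \emph{mod\,$\varphi$-Liouville} if, for every pair, infinitely many reduced triples satisfy \eqref{eqK}. The main result of \cite{Ma} is the following.

\begin{thmnonnum}[Marchese]
If $\varphi(n)$ is decreasing and $\sum\varphi(n)<\infty$, almost every $T\in\De_{\pi_0}$ is mod\,$\varphi$-Diophantine. If $n\varphi(n)$ is decreasing and $\sum\varphi(n)=\infty$, almost every $T\in\De_{\pi_0}$ is mod\,$\varphi$-Liouville.
\end{thmnonnum}

Our main theorem is a necessary and sufficient condition, with no assumption on $\varphi$.

\begin{thm}\label{main}
Let $\pi_0$ be admissible of genus $g\geq2$ and let $\varphi$ be any non-negative sequence. The set of mod\,$\varphi$-Liouville i.e.t.s has full measure in $\De_{\pi_0}$ if
\begin{equation}\label{eqdiv}
\sum_{n\geq1}\min\Big\{\varphi(n),\frac1n\Big\}=\infty,
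\end{equation}
and measure zero otherwise.
\end{thm}

For instance, the theorem applies to the sequence equal to $1/n$ at the primes and to $0$ elsewhere. It is false for $d=2$. There a reduced triple gives a reduced fraction with denominator $n+2$, and \eqref{eqdiv} can hold while $\sum\varphi(n)\phi(n+2)/n$ converges.

For rotations the convergent half of Khinchin Theorem needs no monotonicity. In higher genus it does.

\begin{thm}\label{counter}
There is a sequence with $0<\varphi(n)\leq1/n$ and $\sum\varphi(n)<\infty$ such that, for every admissible $\pi_0$ of genus $g\geq2$, almost no $T\in\De_{\pi_0}$ is mod\,$\varphi$-Diophantine.
\end{thm}

\subsubsection*{The two halves of the dichotomy}

When $d\geq3$ some letter is first in neither row, so there is a pair with $\be=\al$. Hence Theorem \ref{main} follows from the next two propositions, in which $\pi_0$ is any admissible datum and $(\be,\al)$ is a pair.

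\begin{prop}\label{conv}
Suppose that $\sum\varphi(n)<\infty$, or that $\be=\al$ and \eqref{eqdiv} fails. Then for almost every $T\in\De_{\pi_0}$ only finitely many reduced triples $(\be,\al,n)$ satisfy \eqref{eqK}.
\end{prop}

\begin{prop}\label{div}
Suppose that \eqref{eqdiv} holds, and that either $g\geq2$ or $\varphi$ is decreasing. Then for almost every $T\in\De_{\pi_0}$ infinitely many reduced triples $(\be,\al,n)$ satisfy $0<T^nu^b_\be-u^t_\al<\varphi(n)$.
\end{prop}

For decreasing $\varphi$, condition \eqref{eqdiv} is equivalent to $\sum\varphi(n)=\infty$ by Cauchy condensation. So Proposition \ref{div} contains the divergent half of Marchese's theorem in every genus. The proof has the following by-product.

\begin{cor}\label{rigid}
Let $g\geq2$ and let $S$ be a set of positive integers with $\sum_{m\in S}1/m=\infty$, for example the primes. For almost every $T\in\De_{\pi_0}$ there are $m_k\in S$, $m_k\to\infty$, such that $T^{m_k}$ converges to the identity in measure.
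\end{cor}

\subsection*{Some related results}

\subsubsection*{Approximation on translation surfaces}

After \cite{Ma}, Khinchin type theorems for almost every direction on every translation surface were obtained by Chaika \cite{Ch1} and by Marchese, Trevi\~no and Weil \cite{MTW}, who also treat Hausdorff measures. Chaika and Constantine \cite{CC} proved quantitative shrinking target laws. These works assume monotonicity, which allows one to group the times $n$ into geometric blocks. We know of no earlier dichotomy for \eqref{eqK} in higher genus without such an assumption. The conclusion of Corollary \ref{rigid} was proved by Chaika \cite{Ch2} for sets $S$ of density one.

\subsubsection*{Counting}

For arbitrary $\varphi$ each time $n$ has to be treated on its own. The key step is Theorem \ref{count}: for \emph{every} large $n$, the number of well-balanced Rauzy paths with return time exactly $n$ is as large as one expects. Equidistribution of integer i.e.t.s of a given type in dilates of open sets was proved by Delecroix, Goujard, Zograf and Zorich (see \cite{DGZZ}), whereas we need a count on a single level set.

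Several ideas in the proof are borrowed. Cutting a matrix product in two to get a bilinear form is familiar from the work of Bourgain and Kontorovich \cite{BK}, and we estimate this form by dispersion, in the manner of Linnik. Identifying a limit of counting measures through its invariance is Mirzakhani's method \cite{Mi}. Lemma \ref{constant} is a congruence version of the ergodicity of the non-normalized induction, for which see \cite{MN}. The transvections of Lemma \ref{twist} are affine versions of those in \cite{AMY,GR}. Lemma \ref{integral} is modeled on Veech's finiteness of volume \cite{Ve}. Our passage from positive to full measure is close in spirit to \cite{BHV}.

\begin{question}
We leave two problems open. Which non-monotone $\varphi$ make almost every $T$ mod\,$\varphi$-Diophantine? Does Theorem \ref{main} hold in genus one when $\pi_0$ is not a rotation?
\end{question}

\subsection*{Contents of this article}

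\emph{Section 2} recalls the Rauzy--Veech algorithm. \emph{Section 3} relates reduced triples to Rauzy paths and bounds their probability at each time $n$. \emph{Section 4} proves the results stated above, assuming Theorem \ref{count}. \emph{Section 5} proves that theorem.

\section{Background theory}

\subsection{Rauzy--Veech algorithm}\label{RV}

The facts in this subsection can be found in \cite{Ve,Yo}. Almost every i.e.t.\ has no connections, and we consider only those.

Call $W$ and $Z$ the last letters of the two rows, with $\la_W>\la_Z$. They are the \emph{winner} and the \emph{loser}. If $W$ is last in the top row, the step is of \emph{top} type. Then $u^b_Z$ is the rightmost singularity, and $T$ is replaced by its first return map to $(0,u^b_Z)$. The length $\la_W$ becomes $\la_W-\la_Z$, and $Z$ moves just after $W$ in the bottom row. The singularity $u^b_Z$ is replaced by $Tu^b_Z$, and the others stay in place. A \emph{bottom} step is obtained by exchanging the two rows, and $T$ with $T^{-1}$.

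The steps are the arrows of the Rauzy diagram of $\pi_0$, a finite strongly connected graph. Each vertex has one incoming and one outgoing arrow of each type. We write $\ga\prec\ga'$ if the path $\ga'$ begins with $\ga$, and call a family of paths \emph{disjoint} if no two members are so related.

To an arrow attach the matrix $x\mapsto x+x_Ze_W$. To a path attach the product $A_\ga$, so that $A_{\ga\nu}=A_\ga A_\nu$. This is the matrix ${}^tB_\ga$ of \cite{Ma}. The path of $T$ begins with $\ga$ exactly when $\la\in\De_\ga:=A_\ga\RR_+^{\cA}$. The induced map $T^\ga$ then has lengths $\la^\ga=A_\ga^{-1}\la$, and we write $u^{\ga,t}_\xi,u^{\ga,b}_\xi$ for its singularities. Its return times form the primitive integer vector $q^\ga={}^tA_\ga\vec1$. We have $\ip{q^\ga}{\la^\ga}=\|\la\|$, and ${}^tA_\ga\Omega_\pi A_\ga=\Omega_{\pi'}$ if $\ga$ goes from $\pi$ to $\pi'$.

Define integers $l^\ga_\xi,h^\ga_\xi$, initially zero, as follows. A top arrow adds $q_W$ to $l_Z$, and a bottom arrow adds $q_W$ to $h_Z$. Then
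\begin{equation}\label{eqlh}
q^\ga_\xi=l^\ga_\xi+h^\ga_\xi+1,\qquad u^{\ga,b}_\xi=T^{l^\ga_\xi}u^b_\xi,\qquad u^{\ga,t}_\xi=T^{-h^\ga_\xi}u^t_\xi .
\end{equation}
For each singularity, these are the times of first entrance into the domain of $T^\ga$.

Along the path of $T$ one has $\|\la^\ga\|\to0$, and every letter loses. At every vertex there is a loop with positive matrix. For almost every $T$ the path contains each finite path infinitely often, and the cones $\De_\ga$ containing $\la$ shrink to a ray. In particular the $\De_\ga$ generate the measurable cones, up to null sets.

\subsection{Lebesgue measure and distortion}

Our assumptions on $\varphi$ are unchanged if it is multiplied by a constant, so by scaling we may suppose $\|\la\|\leq1$. Let $\PP$ be the normalized Lebesgue measure on this simplex. Then
$$
\PP(\ga):=\PP(\De_\ga)=\prod_\xi(q^\ga_\xi)^{-1}.
$$
We use the following case of \cite[Theorem 5.4]{AGY}.

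\begin{thmnonnum}[Avila--Gou\"ezel--Yoccoz]
There are $C,\vartheta>0$ with the following property. Let $\ga_0$ be a path, $\xi$ a letter, and $0\leq m\leq k$ integers. Given $\De_{\ga_0}$, the conditional probability that $T\in\De_\ga$ for some $\ga\succ\ga_0$ with $\max q^\ga>2^k\max q^{\ga_0}$ and $q^\ga_\xi<2^{k-m}\max q^{\ga_0}$ is at most $C(m+1)^\vartheta2^{-m}$.
\end{thmnonnum}

\begin{lem}\label{balanced}
Fix a vertex $\pi_*$. There is $C_0$ such that, for every path $\ga_0$ and every large $Q$, there is a disjoint family of at least $\frac12\PP(\ga_0)Q^d$ paths $\ga\succ\ga_0$ which end at $\pi_*$ and satisfy $Q\leq q^\ga_\xi\leq C_0Q$ for all $\xi$.
\end{lem}

\begin{proof}
Fix $m$ with $dC(m+1)^\vartheta2^{-m}\leq1/2$, and let $k$ be least with $2^{k-m}\max q^{\ga_0}\geq Q$. Stop the algorithm as soon as $\max q^\ga>2^k\max q^{\ga_0}$. Then $\max q^\ga\leq2^{m+2}Q$, and $\min q^\ga\geq Q$ with conditional probability at least $1/2$. Each such path has probability at most $Q^{-d}$, which gives the count. Finally append to each a shortest path to $\pi_*$.
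\end{proof}

The constants in $\ll$, $\asymp$ and $O(\cdot)$ depend only on $\pi_0$, on the pair, and on the path $\eta$ and cone $\cC$ fixed in \S\ref{targets}. We write $|\cdot|$ for Euclidean norms.

\section{Reduced triples}

Fix a pair $(\be,\al)$. Call an arrow \emph{active} if it is a top arrow with loser $\be$ or a bottom arrow with loser $\al$. Put
$$
n^\ga:=l^\ga_\be+h^\ga_\al<\|q^\ga\|,\qquad
w(\pi):=\sum_{\pi^b(\xi)<\pi^b(\be)}e_\xi-\sum_{\pi^t(\xi)<\pi^t(\al)}e_\xi .
$$
If $\ga$ ends at $\pi$ and $T\in\De_\ga$, put
$$
f^\ga:=u^{\ga,b}_\be-u^{\ga,t}_\al=\ip{w(\pi)}{\la^\ga}.
$$
Both $n^\ga$ and $f^\ga$ change only along active arrows. If $\pi$ is the end of an active top arrow with winner $W$, then $w(\pi)_W=1$.

\subsection{Detection and production of reduced triples}

A \emph{chain} for $T$ is a sequence of open intervals $J_0,\dots,J_n$ containing no singularity, with $TJ_k=J_{k+1}$, such that $u^b_\be$ is an endpoint of $J_0$ and $u^t_\al$ is the opposite endpoint of $J_n$. The endpoints of $J_k$ are then $T^ku^b_\be$ and $T^{k-n}u^t_\al$. The triple $(\be,\al,n)$ is reduced exactly when such a chain exists. The first lemma is a form of the detection theorem of \cite{Ma}.

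\begin{lem}\label{detect}
If $(\be,\al,n)$ is reduced for $T$ and $n\geq1$, then $T\in\De_\ga$ for some $\ga$ ending with an active arrow and having $n^\ga=n$. Moreover $T^nu^b_\be-u^t_\al=f^\ga$.
\end{lem}

\begin{proof}
Since $n^\ga\to\infty$ along the path of $T$, it suffices to show that it cannot jump over $n$. Suppose that $l=l^\ga_\be$ and $h=h^\ga_\al$ satisfy $l+h<n$, and that the next arrow is active, say of top type. The new domain is $(0,T^lu^b_\be)$, and it contains the endpoint $T^{-h}u^t_\al$ of $J_{n-h}$. The point $T^lu^b_\be$ is not in $J_{n-h}$, since otherwise $u^b_\be\in J_{n-h-l}$. It also differs from the other endpoint $T^{n-h}u^b_\be$. So that endpoint lies in the new domain, and the new value of $l$ is at most $n-h$.

When $l+h=n$, the endpoints of $J_l$ are $u^{\ga,b}_\be$ and $u^{\ga,t}_\al$. This gives the last assertion.
\end{proof}

\begin{lem}\label{produce}
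If $T\in\De_\ga$ and $|f^\ga|<\min_\xi\la^\ga_\xi$, then $(\be,\al,n^\ga)$ is reduced for $T$ and $T^{n^\ga}u^b_\be-u^t_\al=f^\ga$.
\end{lem}

\begin{proof}
The interval $J$ between $u^{\ga,b}_\be$ and $u^{\ga,t}_\al$ is by itself a chain for $T^\ga$. We lift it one arrow at a time. By symmetry, consider a top step from $T$ to $T'$, and a chain $(J'_k)$ for $T'$ whose intervals are shorter than every $\la_\xi$.

The $J'_k$ contain no singularity of $T$. After each non-final $J'_k\subset I^t_Z$ insert $TJ'_k$. It lies in $I^b_Z$, which contains no singularity. If $Z\neq\be$ this gives a chain for $T$.

If $Z=\be$, then $J'_0$ has the endpoint $Tu^b_\be\in I^b_W$, so $J'_0\subset I^b_W$. Put $T^{-1}J'_0$ at the beginning. It lies in $I^t_W$, so it contains no top singularity. It is shorter than every $\la_\xi$ and has $u^b_\be$ as an endpoint, so it contains no bottom singularity.

The final chain has $J$ as a member. By \eqref{eqlh}, its last index is $n^\ga$.
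\end{proof}

\begin{lem}\label{vertex}
The sign of $f^\ga$ is positive if the next active arrow of $T$ is of top type, and negative otherwise. There is a vertex $\pi_*$ such that $w(\pi_*)$ has entries of both signs.
\end{lem}

\begin{proof}
Just before an active top arrow, the rightmost singularity is the bottom one labeled $\be$. Just before an active bottom arrow, it is the top one labeled $\al$. This proves the first claim.

As $\|\la^\ga\|\to0$, both singularities move infinitely often. So some active top arrow is followed, among active arrows, by a bottom one. At its end $\pi_*$ we have $w(\pi_*)_W=1$ and $f^\ga<0$.
\end{proof}

\subsection{Integer coordinates for Rauzy paths}

At a vertex $\pi$, consider the following linear forms in $\tau\in\RR^{\cA}$:
$$
h_\xi(\tau)=\sum_{\pi^t(\zeta)<\pi^t(\xi)}\tau_\zeta,\qquad
l_\xi(\tau)=-\sum_{\pi^b(\zeta)<\pi^b(\xi)}\tau_\zeta,\qquad
t(\tau)=-\sum_\zeta\tau_\zeta .
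$$
Put also $q_\xi(\tau)=h_\xi(\tau)+l_\xi(\tau)=-(\Omega_\pi\tau)_\xi$ and $n(\tau)=l_\be(\tau)+h_\al(\tau)=-\ip{w(\pi)}{\tau}$.

\begin{lem}\label{coord}
To each path $\ga$ from $\pi_0$ to $\pi$ one can attach $\tau^\ga\in\ZZ^{\cA}$, with $\|\tau^\ga\|\ll\|q^\ga\|$, so that the following hold.
\begin{enumerate}
\item The forms $h_\xi,l_\xi,q_\xi,n$ take at $\tau^\ga$ the values $h^\ga_\xi,l^\ga_\xi,q^\ga_\xi,n^\ga$, up to $O(1)$.
\item If the last arrow is of top type, with winner $W$ and loser $Z$, then $t(\tau^\ga)=l^\ga_Z-q^\ga_W\geq0$.
\item Each vector is attached to $O(1)$ paths.
\end{enumerate}
\end{lem}

\begin{proof}
List the numbers $h^\ga_\xi$ in the order of the top row as $a_0,\dots,a_{d-1}$, and the $l^\ga_\xi$ in the order of the bottom row as $b_0,\dots,b_{d-1}$. Note that $a_0=b_0=0$. Put $b_d=-a_d=t$, where $t$ is initially $0$, a top arrow resets it to the old value of $l_Z$, and a bottom arrow resets it to the old value of $-h_Z$. Let
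$$
c_\xi=q^\ga_\xi-a_{\pi^t(\xi)}-b_{\pi^b(\xi)}.
$$
A top arrow with $\pi^b(W)=j$ fixes $a_0,\dots,a_{d-1}$ and changes $(b_0,\dots,b_d)$ into
$$
(b_0,\dots,b_{j-1},\,b_{d-1}+q_W,\,b_j,\dots,b_{d-1}).
$$
It therefore changes $(c_W,c_Z)$ into $(0,c_W+c_Z)$ and fixes the other $c_\xi$. The same holds for bottom arrows. Initially all $c_\xi$ equal $1$. So they are always non-negative with sum $d$, and only that of the last winner can vanish.

For $i=\pi^t(\xi)$ and $j=\pi^b(\xi)$ put $\tau^\ga_\xi=a_i-a_{i-1}$. Since $q^\ga_\xi=a_{i-1}+b_{j-1}+1$, we get $b_j-b_{j-1}=-\tau^\ga_\xi+1-c_\xi$. Summing gives (1). Since $t(\tau^\ga)=t$, we also have (2) and the bound on the norm.

For (3) it suffices, by (1), to show that $(\pi,l^\ga,h^\ga)$ determines $\ga$. The path is trivial exactly when $l^\ga=h^\ga=0$. Let $\xi$ and $\zeta$ be the last letters of the top and bottom rows. After a top arrow $q_\xi-b_{\pi^b(\xi)}\leq0$, and after a bottom arrow $q_\zeta-a_{\pi^t(\zeta)}\leq0$. These two numbers add up to $c_\xi+c_\zeta\geq1$, so the two cases exclude each other. Hence the last arrow is determined, and we conclude by induction.
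\end{proof}

\subsection{Measure estimate at a fixed time}

Fix an active top arrow, with end $\pi$ and winner $W$. Let $\cL$ be the set of letters after $W$ in the bottom row of $\pi$. It contains $\be$. Put
\begin{align*}
\cK&=\{\tau:\ t(\tau)\geq0\text{ and }h_\xi(\tau),l_\xi(\tau)\geq0\text{ for all }\xi\},\\
V_0&=\Big\{\tau:\ \textstyle\sum_{\xi\in\cL}\tau_\xi=0\text{ and }\tau_\xi=0\text{ for }\xi\notin\cL\cup\{W\}\Big\}.
\end{align*}
The cone $\cK$ contains no line. By admissibility, the vector $(\pi^b(\xi)-\pi^t(\xi))_\xi-e_W$ lies in its interior.

\begin{lem}\label{integral}
Let $\ell$ be a linear form which is non-negative on $\cK$ and not identically zero on $V_0$. Put $F=(q_W+\ell)^{-1}\prod_{\xi\neq W}q_\xi^{-1}$. Then $F$ is integrable on $\cK\cap\{1\leq|\tau|\leq2\}$.
\end{lem}

\begin{proof}
Let $V$ be the span of a proper non-zero face of $\cK$. We claim that fewer than $\operatorname{codim}V$ of the $d$ factors of $1/F$ vanish on $V$.

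Let $S$ be the set of $\xi$ such that $q_\xi$ vanishes on $V$. We may assume $S\neq\emptyset$. For $\xi\in S$, both $h_\xi$ and $l_\xi$ vanish on $V$. On $\cK$ we have $l_\xi-\tau_\xi\geq0$, and $h_\xi+\tau_\xi\geq0$ if $\xi\neq W$. Hence $\tau_\xi=0$ on $V$ for $\xi\in S\setminus\{W\}$. If $W\in S$, then $\tau_W=-t$ on $V$.

Suppose first that $\tau_\xi=0$ on $V$ for all $\xi\in S$. Then $\operatorname{codim}V\geq\#S$. If equality held, these equations would define $V$. The vanishing of $h_\xi$ and $l_\xi$ for $\xi\in S$ would then make $S$ an initial segment of both rows, which is impossible.

Otherwise $W\in S$ and $t$ does not vanish on $V$. The last letter $Z$ of the bottom row is not in $S$, because $l_Z-\tau_Z=t$. On $V$ we have $\#S$ independent equations, namely $\tau_\xi=0$ for $\xi\in S\setminus\{W\}$ and $\sum_{\xi\notin S}\tau_\xi=0$. If they do not define $V$, the claim holds. If they do, take $\xi\in S$. The form $l_\xi$ vanishes on $V$ and does not involve $\tau_Z$, so it involves only letters of $S\setminus\{W\}$. Thus $S=\cA\setminus\cL$ and $V=V_0$. But then $q_W+\ell$ does not vanish on $V$, and the claim holds again.

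Triangulate $\cK$ into simplicial cones. The claim passes to their proper non-zero faces. In one of these cones, consider the region where the coordinates satisfy $x_1\geq\dots\geq x_d>0$. There each factor of $1/F$ is comparable to one coordinate. By the claim, fewer than $d-j$ of these coordinates have index greater than $j$, for $1\leq j<d$. In the variables $s_j=x_{j+1}/x_j\in(0,1]$ this gives $F\,dx\ll x_1^{-1}dx_1\,ds_1\cdots ds_{d-1}$.
\end{proof}

\begin{prop}\label{upper}
Let $n\geq1$ and $\epsilon>0$. The probability that $(\be,\al,n)$ is reduced and $|T^nu^b_\be-u^t_\al|<\epsilon$ is $O(\epsilon)$. If $\be=\al$, the probability that $(\be,\al,n)$ is reduced is $O(1/n)$.
\end{prop}

\begin{proof}
By Lemma \ref{detect} and symmetry, it is enough to consider the paths $\ga$ with $n^\ga=n$ which end with the arrow fixed above.

Let $\ell$ be one of the forms $t,q_\xi,h_\al$, and let $\ell^\ga\geq0$ be the corresponding integer $t(\tau^\ga),q^\ga_\xi,h^\ga_\al$. If $\ell$ does not vanish on $V_0$, then
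\begin{equation}\label{eqsum}
\sum_\ga\frac1{(q^\ga_W+\ell^\ga)\prod_{\xi\neq W}q^\ga_\xi}\ll\frac1n .
\end{equation}
To see this, fix a large vector $\tau^*$ in the interior of $\cK$. By Lemma \ref{coord}, the cubes $\tau^\ga+\tau^*+[0,1]^{\cA}$ have bounded overlap and lie in $\cK\cap\{n\leq n(\tau)\leq n+C\}$, for some constant $C$. On each cube, the corresponding term of \eqref{eqsum} is $O(F)$. Since $F$ is homogeneous of degree $-d$, Lemma \ref{integral} shows that its integral over this region is a constant times $\log(1+C/n)$. This proves \eqref{eqsum}.

As $w(\pi)_W=1$, integrating first in $\la^\ga_W$ gives
$$
\PP(\De_\ga\cap\{|f^\ga|<\epsilon\})\ll\epsilon\prod_{\xi\neq W}(q^\ga_\xi)^{-1}.
$$
Also $q^\ga_W+t(\tau^\ga)=l^\ga_\be\leq n$. So \eqref{eqsum} with $\ell=t$ proves the first statement.

Now let $\be=\al$, so that $\al\in\cL$. Let $T\in\De_\ga$ have a chain $J_0,\dots,J_n$, and put $l=l^\ga_\be$. The endpoints of $J_l$ are $u^{\ga,t}_\al$ and $u^{\ga,b}_\be$. We have
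$$
u^{\ga,t}_\al>u^{\ga,b}_W .
$$
Indeed, otherwise $u^{\ga,b}_W\in J_l$, and since $l^\ga_W<q^\ga_W\leq l$ the chain would meet the singularity $u^b_W$. This inequality forces some letter of $\cL$ to precede $\al$ in the top row. So we may assume that $h_\al$ does not vanish on $V_0$. There are two cases.

If $u^{\ga,t}_W<u^{\ga,b}_\be$, then $u^{\ga,t}_W\in J_l$. The chain avoids $u^t_W$, so $h^\ga_\al=n-l<h^\ga_W<q^\ga_W$. The total probability of such paths is $O(1/n)$, by \eqref{eqsum} with $\ell=h_\al$.

Otherwise $\la^\ga_W<\sum_{\xi\in\cL}\la^\ga_\xi$. Since $\la^\ga_\zeta\leq1/q^\ga_\zeta$ for every $\zeta$, we get $\la^\ga_W\ll1/(q^\ga_W+q^\ga_\xi)$ for some $\xi\in\cL$. This case has probability $O(1/n)$, by \eqref{eqsum} with $\ell=q_\xi$. This form does not vanish on $V_0$ because it involves $\tau_W$.
\end{proof}

\section{Dichotomy for arbitrary sequences}

\subsection{Proof of the convergent case}

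By Proposition \ref{upper}, the probability that $(\be,\al,n)$ is a reduced solution of \eqref{eqK} is $O(\varphi(n))$. If $\be=\al$, it is $O(\min\{\varphi(n),1/n\})$. The Borel--Cantelli lemma gives Proposition \ref{conv}.

\subsection{Reference path and targets}\label{targets}

To an arrow attach the affine map $x\mapsto x+(x_Z+\chi)e_W$, where $\chi=1$ if the arrow is active and $\chi=0$ otherwise. Extend this to paths by $\Phi_{\ga\nu}=\Phi_\ga\circ\Phi_\nu$, and write $\Phi_\ga(x)=A_\ga x+M^\ga$. An active arrow appended to $\ga$ adds $A_\ga e_W$ to $M^\ga$. Hence
\begin{equation}\label{eqbil}
\|M^\ga\|=n^\ga,\qquad n^{\ga\nu}=n^\ga+\ip{q^\ga}{M^\nu}.
\end{equation}

From now on $\pi_*$ is the vertex of Lemma \ref{vertex}, $w=w(\pi_*)$ and $\Omega=\Omega_{\pi_*}$. Fix a loop $\eta_0$ at $\pi_*$ such that all entries of $A_{\eta_0}$ and $M^{\eta_0}$ are positive. For example, take a positive loop followed by a loop containing an active arrow. Put $\eta=\eta_0\eta_0$.

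Let $\cG$ and $\cG_*$ be the sets of paths which end with $\eta$ and start at $\pi_0$ and at $\pi_*$ respectively. For these paths $q^\ga_\xi\asymp n^\ga$ for all $\xi$. Put
$$
\cG(n)=\{\ga\in\cG:n^\ga=n\},\qquad\cM=\{M^\nu:\nu\in\cG_*\}.
$$

\begin{lem}\label{free}
The map $\nu\mapsto M^\nu$ is injective on $\cG_*$. For each loop $\sigma$ at $\pi_*$, the sets $\Phi_\sigma(\cM)$ and $\cM\cap\Phi_\sigma(\ZZ_{>0}^{\cA})$ differ by finitely many points.
\end{lem}

\begin{proof}
The points of $\cM$ are the $\Phi_\sigma(M^\eta)$, with $\sigma$ a loop at $\pi_*$. The map of an arrow strictly increases the norm on $\ZZ_{>0}^{\cA}$, and sends this set into its subset $\{x_W>x_Z\}$. So the two arrows leaving a vertex have disjoint images. Consequently, if $\Phi_\sigma(\ZZ_{>0}^{\cA})$ meets $\Phi_{\sigma'}(\ZZ_{>0}^{\cA})$, one of $\sigma,\sigma'$ begins with the other. Both claims follow.
\end{proof}

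Fix an open cone $\cC\subset\RR_+^{\cA}$ which meets $w^\perp$. Except in the proof of Corollary \ref{rigid}, we can take $\cC=\RR_+^{\cA}$. For $0\leq\psi\leq1$ put
$$
U(\psi)=\{x\in\cC:\ 0<\ip wx<\psi\min_\xi x_\xi\}.
$$
Its intersection with $\{\|x\|\leq1\}$ has volume $\asymp\psi$. Given a sequence $0\leq\psi_n\leq1$, define for $\ga\in\cG(n)$ the \emph{target} $E_\ga=A_\ga U(\psi_n)$. Then
\begin{equation}\label{eqE}
\PP(E_\ga)\asymp\psi_nn^{-d}.
\end{equation}
If $T\in E_\ga$, Lemma \ref{produce} shows that $(\be,\al,n)$ is reduced, with
\begin{equation}\label{eqprod}
0<T^nu^b_\be-u^t_\al=f^\ga<\psi_n\min_\xi\la^\ga_\xi\leq\psi_n\|\la\|/n .
\end{equation}
Taking $\psi_n=\min\{1,n\varphi(n)\}$, we see that Proposition \ref{div} for $g\geq2$ follows from the next statement.

\begin{prop}\label{hit}
If $g\geq2$ and $\sum\psi_n/n=\infty$, almost every $T\in\De_{\pi_0}$ lies in infinitely many targets.
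\end{prop}

\subsection{Weak independence}

\begin{lem}\label{slab}
If $\nu\in\cG_*$ and $\De_\nu$ meets $U(\psi)$, then $0<\ip w{M^\nu}\ll\psi\|M^\nu\|$.
\end{lem}

\begin{proof}
Write $\nu=\nu'\eta_0$, and let $\nu_1\prec\nu'$ be the initial segment ending with the first active arrow. By Lemma \ref{vertex}, the form $\ip w\cdot$ has constant sign on $\De_{\nu_1}$, and this sign is positive. So for $\nu_1\prec\sigma\prec\nu$ the vector $p^\sigma={}^tA_\sigma w$ is non-negative and non-zero.

At $\sigma=\nu_1$ the number $\ip w{M^\sigma}$ is an entry of $p^\sigma$. Each later arrow adds $p_W$ to $\|p^\sigma\|$ and $\chi p_W$ to $\ip w{M^\sigma}$. Hence $0\leq\ip w{M^\sigma}\leq\|p^\sigma\|$ throughout. Moreover $\ip w{M^\nu}\geq\ip{p^{\nu'}}{M^{\eta_0}}>0$.

The entries of $p^\nu={}^tA_{\eta_0}p^{\nu'}$ are comparable to each other. Choosing $x>0$ with $A_\nu x\in U(\psi)$, we get
$$
\|p^\nu\|\,\|x\|\ll\ip w{A_\nu x}\leq\psi\|q^\nu\|\,\|x\|\ll\psi\|M^\nu\|\,\|x\| .\qedhere
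$$
\end{proof}

In the rest of this subsection $g\geq2$. Fix a basis of the lattice $\Lambda=w^\perp\cap\ZZ^{\cA}$. For $v\in\ZZ^{\cA}$ let $v_\Lambda\in\ZZ^{d-1}$ be the vector of scalar products of $v$ with this basis. If $v_\Lambda\neq0$, put $H(v)=|v_\Lambda|/\gcd(v_\Lambda)$. The kernel of $v$ in $\Lambda$ has covolume $\asymp H(v)$, and it contains $d-2$ independent vectors of norm $O(H(v))$. Therefore
\begin{equation}\label{eqlat}
\#\{x\in\Lambda:\ \ip vx=0,\ |x|\leq X\}\ll X^{d-2}/H(v)\qquad\text{for }X\gg H(v).
\end{equation}
Since $\Lambda$ contains a positive vector, $|q^\ga_\Lambda|\asymp n$ for $\ga\in\cG(n)$. For $K\geq1$ let $\cG_K(n)$ be the set of $\ga\in\cG(n)$ with $\gcd(q^\ga_\Lambda)\leq K$.

\begin{lem}\label{prune}
We have $\#\cG(n)\ll n^{d-1}$. For $n\geq K$ we have $\#(\cG(n)\setminus\cG_K(n))\ll n^{d-1}/K$.
\end{lem}

\begin{proof}
By Lemma \ref{coord}, $\|\tau^\ga\|\ll n$ and $\ip w{\tau^\ga}=-n+O(1)$. This gives the first bound.

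The restriction of $\Omega$ to $w^\perp$ has rank at least $2g-2\geq2$, so there are $v_1,v_2\in\Lambda$ with $\ip{\Omega v_1}{v_2}\neq0$. The forms $\ip w\tau$, $\ip{\Omega\tau}{v_1}$, $\ip{\Omega\tau}{v_2}$ are then independent. So each value of $(\ip{q^\ga}{v_1},\ip{q^\ga}{v_2})$ comes from $O(n^{d-3})$ paths. Only $O(n^2/K)$ integer pairs of size $O(n)$ have a common divisor greater than $K$.
\end{proof}

Put
$$
S_N=\sum_{n\leq N}\ \sum_{\ga\in\cG_K(n)}1_{E_\ga},\qquad\Psi_N=\sum_{n\leq N}\frac{\psi_n}n .
$$

\begin{lem}\label{second}
We have $\int S_N^2\,d\PP\ll K\Psi_N^2+\Psi_N$.
\end{lem}

\begin{proof}
Two targets can meet only if their paths are of the form $\ga$ and $\ga\nu$. There are $O(1)$ paths $\nu$ shorter than $\eta$. By \eqref{eqE} and Lemma \ref{prune}, they contribute $O(\Psi_N)$.

The other $\nu$ belong to $\cG_*$ and are determined by $M=M^\nu$. Let $n=n^\ga$, $m=n^{\ga\nu}$, $L=m/n$ and $X=\psi_nL$. If the targets meet, \eqref{eqbil} and Lemma \ref{slab} give
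\begin{equation}\label{eqpair}
\ip{q^\ga}M=m-n,\qquad\|M\|\ll L,\qquad0<\ip wM\ll X .
\end{equation}
We claim that for fixed $n<m$ there are $O(Kn^{d-2}XL^{d-2})$ such pairs $(\ga,M)$. Multiplying by $\PP(E_{\ga\nu})\ll\psi_mm^{-d}$ gives $O(K\psi_n\psi_m/(nm))$, so the claim proves the lemma.

\emph{Case $L\geq n$.} Fix $\ga$ and the value of $\ip wM$, in $O(n^{d-1}X)$ ways. Since $n/K\ll H(q^\ga)\ll L$, the bound \eqref{eqlat} leaves $O(KL^{d-2}/n)$ choices for $M$.

\emph{Case $L<n$.} Fix $M$. By Lemma \ref{coord}, each of $\ip w{\tau^\ga}$ and $q^\ga+\Omega\tau^\ga$ takes $O(1)$ values. Once these are fixed, \eqref{eqpair} fixes $\ip{\Omega M}{\tau^\ga}$. By \eqref{eqlat} there are $O(n^{d-2}/H(\Omega M))$ choices for $\ga$. It remains to check that $(\Omega M)_\Lambda\neq0$ and that
\begin{equation}\label{eqH}
\sum_M1/H(\Omega M)\ll XL^{d-2},
\end{equation}
where $M$ runs over positive vectors satisfying the last two conditions of \eqref{eqpair}.

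The forms $M\mapsto\ip{\Omega M}u$, with $u\in\Lambda$, span a space of dimension at least $2g-1\geq3$. We choose three independent ones $y_1,y_2,y_3$ as follows.
\begin{itemize}
\item Suppose $w=\Omega u$ for some $u$, which we may take rational. Then $u\in w^\perp$, so we can take for $y_1$ a positive multiple of $\ip wM$. Put $Y=X$.
\item Otherwise $w^\perp+\ker\Omega=\RR^{\cA}$. Let $\xi$ be the first letter of the top row. We can take for $y_1$ a positive multiple of $(\Omega M)_\xi$, which is positive for $M>0$. The forms $y_1,y_2,y_3,\ip wM$ are independent. Put $Y=L$.
\end{itemize}
In both cases $1\leq y_1\ll Y\leq L$ and $|y|\ll L$, and each value of $y=(y_1,y_2,y_3)$ is taken $O(XL^{d-3}/Y)$ times. In particular $(\Omega M)_\Lambda\neq0$. Also $1/H(\Omega M)\ll\gcd(y)/|y|$. Sorting by $r=\gcd(y)$, we find
$$
\sum_y\frac{\gcd(y)}{|y|}\ll\sum_{r\geq1}\frac Yr\cdot\frac Lr\ll YL .
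$$
This gives \eqref{eqH}.
\end{proof}

\subsection{Proof of the divergent case}

Theorem \ref{count} below provides $c>0$ such that, for every path $\ga_0$ from $\pi_0$ and all large $n$,
\begin{equation}\label{eqcount}
\#\{\ga\in\cG(n):\ga_0\prec\ga\}\geq c\,\PP(\ga_0)\,n^{d-1}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{hit}]
Let $\cZ$ be the cone of those $T$ which lie in finitely many targets, and suppose $\PP(\cZ)>0$. Take $K$ large in terms of $\PP(\cZ)$. Let $\cV$ be a finite disjoint union of cones $\De_{\ga_0}$ with $\PP(\cV)\geq\PP(\cZ)/2$. By \eqref{eqE}, \eqref{eqcount} and Lemma \ref{prune},
$$
\liminf_{N\to\infty}\int_{\cV}\frac{S_N}{\Psi_N}\,d\PP\gg\PP(\cZ).
$$
On the other hand, $S_N/\Psi_N$ tends to zero pointwise on $\cZ$, and its $L^2$ norm is $O(\sqrt K)$ by Lemma \ref{second}. So its integral over $\cZ$ tends to zero, and the left-hand side above is $O\big(\sqrt{K\,\PP(\cV\setminus\cZ)}\big)$. We can choose $\cV$ with $\PP(\cV\setminus\cZ)$ arbitrarily small, a contradiction.
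\end{proof}

\begin{proof}[Proof of Proposition \ref{div} for decreasing $\varphi$, in any genus]
Fix a large integer $b$. On the block $b^k\leq n<b^{k+1}$ let $\psi_n$ be the constant $\psi^{(k)}=\min\{1,b^k\varphi(b^{k+1})\}$. Then $\psi_n\leq n\varphi(n)$ and $\sum\psi^{(k)}=\infty$. Define $S_N$ with $\cG(n)$ in place of $\cG_K(n)$.

By Lemma \ref{coord}, there are $O(b^{kd})$ paths of $\cG$ with $n^\ga$ in block $k$. Apply Lemma \ref{balanced} with $Q=b^k$ and append $\eta$. For large $k$, this shows that at least $\frac12\PP(\ga_0)b^{kd}$ of them begin with $\ga_0$, which replaces \eqref{eqcount}.

Given $\ga$ in block $k$, Lemmas \ref{free} and \ref{slab} show that $O(\psi^{(k)}b^{(k'-k)d})$ paths $\nu\in\cG_*$ have $\ga\nu$ in block $k'$ and $E_{\ga\nu}\cap E_\ga\neq\emptyset$. So these two blocks contribute $O(\psi^{(k)}\psi^{(k')})$ to the second moment, which replaces Lemma \ref{second}. The preceding proof now applies, with $N$ running through the ends of the blocks.
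\end{proof}

This completes the proof of Proposition \ref{div}, and hence of Theorem \ref{main}.

\subsection{Non-reduced triples and rigidity}

Take $\be=\al$ and $T\in E_\ga$, and put $m=n^\ga+1=q^\ga_\al$. On the top interval of $T^\ga$ labeled $\al$, the maps $T,\dots,T^m$ are translations, and $T^m$ is the translation by $f^\ga>0$. By \eqref{eqlh}, it follows that
\begin{equation}\label{eqmult}
T^{pm-1}u^b_\al-u^t_\al=pf^\ga\qquad\text{for integers $p\geq1$ with }pf^\ga<\la^\ga_\al .
\end{equation}

\begin{proof}[Proof of Theorem \ref{counter}]
For $i\geq1$ choose a finite set $P_i$ of primes with $\sum_{p\in P_i}1/p\geq2^i$, and let $D_i$ be their product. Put $\cN_0=\{1\}$. Inductively, choose a finite set $\cN_i$ of integers $N\equiv D_i\pmod{D_i^2}$, all greater than $D_i\max\cN_{i-1}$, and weights $0<\epsilon_N\leq1/N$ with $\sum_{N\in\cN_i}\epsilon_N=2^{-i}$. Put $\varphi(N-1)=\epsilon_N$ for these $N$, and $\varphi(n)=2^{-n}$ elsewhere. Then $\varphi(n)\leq1/n$ and $\sum\varphi(n)<\infty$.

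The integers $m=N/p$, for $i\geq1$, $N\in\cN_i$ and $p\in P_i$, are all distinct. Indeed the size of $m$ determines $i$, and $p$ is the only prime of $P_i$ not dividing $m$. Fix $s\geq1$. Put
$$
\psi_{m-1}=\frac{(m-1)\epsilon_N}{sp}\leq\frac1{p^2},
$$
and $\psi_n=0$ elsewhere. Each $i$ contributes at least $1/s$ to $\sum\psi_n/n$. By Proposition \ref{hit}, almost every $T$ lies in infinitely many targets. If $\|\la\|\leq s$, then \eqref{eqprod} gives $pf^\ga<\min\{\epsilon_N,\la^\ga_\al\}$ for each of them. By \eqref{eqmult}, the triple $(\al,\al,N-1)$ satisfies \eqref{eqK}. Since $s$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
Let $\psi_n=1$ if $n+1\in S$ and $\psi_n=0$ otherwise. Since $\be=\al$ we have $w_\al=0$. So for small $\delta>0$ the cone $\cC=\{x\in\RR_+^{\cA}:x_\al>(1-\delta)\|x\|\}$ meets $w^\perp$. Almost every $T$ lies in infinitely many targets $E_\ga$, and for these $m\in S$.

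The entries of $q^\ga$ are comparable, with constants independent of $\delta$. So the tower of height $m$ over the interval labeled $\al$ covers a proportion $1-O(\delta)$ of the domain. Also $f^\ga\ll\delta\la^\ga_\al$. Hence $T^m$ is the translation by $f^\ga$ outside a proportion $O(\delta)$ of the domain. Let $\delta\to0$ along a sequence.
\end{proof}

\section{Main technical results}

Throughout this section $g\geq2$, and $C_0$ is the constant of Lemma \ref{balanced}.

\subsection{Distribution of $\cM$}

\begin{prop}\label{equi}
There is $c>0$ with the following property. Fix an integer $D\geq1$ and $0<\delta\leq1/4$, and let $L$ be large in terms of these. Then for all $v\in[1,C_0]^{\cA}$, all $s\in[1/2,1]$, all primitive $q\in\ZZ^{\cA}$ and all $m\in\ZZ$,
$$
\#\Big\{M\in\cM:\ s-\delta\leq\frac{\ip vM}L<s,\ \ \ip qM\equiv m\bmod D\Big\}\geq c\,\frac{\delta L^d}D .
$$
\end{prop}

For $z\in(\ZZ/D\ZZ)^{\cA}$, consider the measure which gives mass $(D/L)^d$ to each point $M/L$ with $M\in\cM$ and $M\equiv z$. Every sequence $L\to\infty$ has a subsequence along which all these measures converge weakly on compact sets. Fix such a subsequence. Comparison with the full lattice shows that the limits have densities $0\leq\rho_z\leq1$ on $\RR^{\cA}_+$. By Lemma \ref{free}, for every loop $\sigma$ at $\pi_*$,
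\begin{equation}\label{eqinv}
\rho_{\Phi_\sigma z}(A_\sigma x)=\rho_z(x)\qquad\text{for almost every }x\in\RR_+^{\cA}.
\end{equation}

\begin{lem}\label{constant}
Each $\rho_z$ is almost everywhere constant.
\end{lem}

\begin{proof}
For $\|\la\|=1$, regard $s\mapsto\rho_z(s\la)$ as an element of the separable space $L^1([1/j,j])$, for each integer $j$. The cones $\De_\sigma$ generate, so the martingale convergence theorem applies. It shows that for almost every $\la$, and all $z$ and $j$, the mean of
$$
\int_{1/j}^j|\rho_z(s\la')-\rho_z(s\la)|\,ds
$$
over $\la'\in\De_\sigma$, $\|\la'\|=1$, tends to zero as $\sigma$ runs along the path of $(\pi_*,\la)$.

Fix a typical $\la$ and put $F_z(s)=\rho_z(s\la)$. Take initial segments $\sigma_k\in\cG_*$ of its path, of increasing length, and put $\epsilon_k=1/\|q^{\sigma_k}\|$. After passing to a subsequence, $\epsilon_kq^{\sigma_k}$ tends to a positive vector $v$, and all $\Phi_{\sigma_k}$ induce the same permutation $\Phi$ modulo $D$.

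The map $x\mapsto\epsilon_kA_{\sigma_k}x$ sends the region $\{x>0:1/j\leq\ip{\epsilon_kq^{\sigma_k}}x\leq j\}$, of bounded volume, onto $\De_{\sigma_k}\cap\{1/j\leq\|x\|\leq j\}$. Being linear, it preserves normalized volume. Therefore
\begin{equation}\label{eqlim}
\rho_z(\epsilon_kx)=\rho_{\Phi z}(\epsilon_kA_{\sigma_k}x)\longrightarrow F_{\Phi z}(\ip vx)\qquad\text{in }L^1_{\rm loc}(\RR_+^{\cA}).
\end{equation}
The limit functions again satisfy \eqref{eqinv}. Apply this to the loop $\sigma$ at $\pi_*$ made of top arrows with a single winner $W$. The vector $v'={}^tA_\sigma v$ differs from $v$ and has the same $W$-coordinate, so it is not proportional to $v$. We obtain $F_{\Phi z}(\ip vx)=F_{\Phi\Phi_\sigma z}(\ip{v'}x)$. Hence $F_{\Phi z}(s)=F_{\Phi\Phi_\sigma z}(s')$ for almost every $(s,s')$ in an open cone of the plane. It follows that every $F_z$ is constant.

This holds for almost every $\la$, so $\rho_z$ is invariant under dilations. Then the left-hand side of \eqref{eqlim} is $\rho_z(x)$, and the right-hand side is constant.
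\end{proof}

We now regard the $\rho_z$ as numbers. Lemma \ref{balanced}, applied to the trivial path at $\pi_*$, shows that $\cM$ has $\gg L^d$ points of norm at most $L$. Hence
\begin{equation}\label{eqmass}
\sum_z\rho_z\gg D^d .
\end{equation}
Put $y(z)=w-\Omega z$, and define $\mathsf t_\xi(z)=z+y(z)_\xi e_\xi$. The coordinate $y(z)_\xi$ does not depend on $z_\xi$, so $\mathsf t_\xi^k(z)=z+ky(z)_\xi e_\xi$.

\begin{lem}\label{twist}
The function $z\mapsto\rho_z$ is invariant under all the $\mathsf t_\xi$. It vanishes if $y(z)\equiv0$ modulo some prime dividing $D$.
\end{lem}

\begin{proof}
At any vertex put $y_\pi(x)=w(\pi)-\Omega_\pi x$. For a path $\sigma$ from $\pi$ to $\pi'$ we have
\begin{equation}\label{eqy}
{}^tA_\sigma\,y_\pi(\Phi_\sigma x)=y_{\pi'}(x).
\end{equation}
It suffices to check this for one arrow. The linear parts agree by \S\ref{RV}. The constant parts agree because an arrow adds $\chi\,(\Omega_\pi\la)_W$ to $u^b_\be-u^t_\al$. Taking $x=0$ in \eqref{eqy} shows that $y(M)$ is primitive for $M\in\cM$, since $w$ is primitive. This is the second claim.

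Let $\sigma$ be a shortest path from $\pi_*$ to a vertex $\pi$ where $\xi$ is last in some row. Then $\xi$ never loses along $\sigma$, so $A_\sigma e_\xi=e_\xi$. Let $\kappa$ be the simple loop at $\pi$ in which $\xi$ always wins. If $\xi$ is last in the top row, and $\cL$ is the set of letters after it in the bottom row, then
$$
\Phi_\kappa(x)=x+\Big(\sum_{\zeta\in\cL}x_\zeta+1_{\be\in\cL}\Big)e_\xi=x+y_\pi(x)_\xi e_\xi .
$$
If $\xi$ is last in the bottom row, one gets $x-y_\pi(x)_\xi e_\xi$ in the same way. By \eqref{eqy}, $\Phi_\sigma\Phi_\kappa\Phi_\sigma^{-1}=\mathsf t_\xi^{\pm1}$. If $\sigma'$ leads back to $\pi_*$, this map equals $\Phi_{\sigma\kappa\sigma'}\Phi_{\sigma\sigma'}^{-1}$. It therefore preserves $\rho$, by \eqref{eqinv}.
\end{proof}

\begin{lem}\label{local}
Let $O$ be an orbit in $(\ZZ/D\ZZ)^{\cA}$ of the group generated by the $\mathsf t_\xi$, on which $y$ is non-zero modulo every prime dividing $D$. Let $q$ be primitive and $m\in\ZZ$. Then the proportion of $z\in O$ with $\ip qz\equiv m$ is $\gg1/D$.
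\end{lem}

\begin{proof}
By the Chinese remainder theorem and the formula for $\mathsf t_\xi^k$, the orbit is a product of orbits modulo prime powers. So it suffices to obtain a proportion at least $c_p/D$ when $D$ is a power of $p$, with $\prod_pc_p>0$.

Call $\xi$ \emph{free} at $z$ if $y(z)_\xi\not\equiv0\bmod p$. We can then change $z_\xi$ arbitrarily while staying in $O$. At each point of $O$ some letter is free.

Join $\xi$ and $\zeta$ if $\Omega_{\xi\zeta}\neq0$, in which case $\Omega_{\xi\zeta}=\pm1$. This graph is connected, by admissibility. If $\xi$ is free and a neighbor is not, adding $1$ to $z_\xi$ makes the neighbor free. So any letter $\zeta$ can be made free by a sequence of moves. Freeness depends only on $z\bmod p$. We can thus perform these moves, add $pe_\zeta$, and undo the moves. It follows that $O$ is invariant under translation by $p\ZZ^{\cA}$. Since $q\not\equiv0\bmod p$, this reduces us to $D=p$.

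Choose $\zeta$ with $q_\zeta\not\equiv0$. The orbit contains a whole line in the direction $e_\zeta$, on which $\ip qz$ takes every value. So $c_p=p^{1-d}$ works for every $p$.

Now let $p$ be large. If $\xi$ is free, then for at least $p-d$ values of $z_\xi$ all its neighbors are free, while the other letters are unaffected. So $O$ contains a point where all letters are free. Changing the coordinates one after another, while keeping this property, we reach at least $(p-d)^d>p^d/2$ points. Thus there is only one such orbit, and $O=\{y\neq0\}$. Its complement has at most $p^{d-4}$ points, because $\Omega$ has rank at least $4$ modulo $p$. Hence $c_p=1-p^{-3}$ works.
\end{proof}

\begin{proof}[Proof of Proposition \ref{equi}]
Lemmas \ref{twist} and \ref{local}, together with \eqref{eqmass}, give
$$
\sum_{\ip qz\equiv m}\rho_z\gg D^{d-1}.
$$
The slab $\{x>0:s-\delta\leq\ip vx<s\}$ has volume $\gg\delta$. The constants do not depend on $D$, on $\delta$, or on the subsequence. If the proposition failed along a sequence $L\to\infty$, we could assume that $v$, $s$ and the measures converge, and that $q$ and $m$ are constant modulo $D$. For small $c$ this contradicts the two bounds above.
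\end{proof}

\subsection{Main estimate}

\begin{thm}\label{count}
Let $g\geq2$. There is $c>0$ such that, for every path $\ga_0$ starting at $\pi_0$ and every $n\geq n_0(\ga_0)$, at least $c\,\PP(\ga_0)n^{d-1}$ paths of $\cG(n)$ begin with $\ga_0$.
\end{thm}

We use one classical fact \cite{Sch}: the number of primitive sublattices of $\ZZ^4$ of rank two and covolume at most $Y$ is $O(Y^4)$.

\begin{proof}
Put $Q=n^{2/7}$ and $L=n/Q=Q^{5/2}$. Let $\cP$ be the family given by Lemma \ref{balanced}. It is disjoint, so by \eqref{eqbil} it suffices to bound from below
$$
\Sigma=\#\{(\ga,M)\in\cP\times\cM:\ n^\ga+\ip{q^\ga}M=n\}.
$$

\emph{Step 1: the main term.} Fix a large $R$. Let $\delta=R^{-3}$, and let $D$ be divisible by all positive integers up to $dC_0^2R$. Let $k$ be the uniform probability on the multiples of $D$ in $(0,\delta n]$. Put
$$
\Sigma'=\sum_{\ga\in\cP}\sum_{M\in\cM}k\big(n-n^\ga-\ip{q^\ga}M\big).
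$$
Apply Proposition \ref{equi} with $v=q^\ga/Q$ and $s=1-n^\ga/n$. For large $n$ it gives
\begin{equation}\label{eqmain}
\Sigma'\gg\#\cP\,L^d/n\gg\PP(\ga_0)\,n^{d-1},
\end{equation}
with constants independent of $R$ and $\ga_0$.

\emph{Step 2: dispersion.} Write $e(x)=e^{2\pi ix}$ and $\hat k(\te)=\sum_jk(j)e(-j\te)$. Then $\Sigma-\Sigma'=\sum_{M\in\cM}G(M)$, where
$$
G(M)=\sum_{\ga\in\cP}\int_0^1\big(1-\hat k(\te)\big)\,e\big(\te(n-n^\ga-\ip{q^\ga}M)\big)\,d\te .
$$
A positive vector $M$ with $G(M)\neq0$ lies in $[0,L]^{\cA}$. On this cube the non-negative function
$$
\omega(M)=\prod_\xi2\Big(\frac{\sin(M_\xi/L)}{M_\xi/L}\Big)^2
$$
is at least $1$. By Poisson summation, $\sum_{M\in\ZZ^{\cA}}\omega(M)e(\ip xM)$ is $O(L^d)$, and it vanishes unless $x$ is within $1/L$ of $\ZZ^{\cA}$ in every coordinate. By Cauchy--Schwarz,
\begin{equation}\label{eqCS}
|\Sigma-\Sigma'|^2\ll L^d\sum_{M\in\ZZ^{\cA}}\omega(M)|G(M)|^2\ll L^{2d}\sum_{\ga,\ga'\in\cP}I(q^\ga,q^{\ga'}).
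\end{equation}
Here $I(q,q')$ is the integral of $|1-\hat k(\te)|\leq2$ over the set of $(\te,\te')\in(\RR/\ZZ)^2$ such that
\begin{equation}\label{eqX}
\te q-\te'q'=z+O(1/L)\qquad\text{for some }z\in\ZZ^{\cA}.
\end{equation}

Choose four independent rows of $\Omega$, and let $\bar q\in\ZZ^4$ be the corresponding coordinates of $q$. By Lemma \ref{coord}, each value of $\bar q^\ga$ comes from $O(Q^{d-4})$ paths of $\cP$. In particular $\#\cP\ll Q^d$. We split the last sum in \eqref{eqCS} into three parts.

\emph{Step 3: $\bar q$ and $\bar q'$ proportional.} The number of such pairs $(\bar q,\bar q')$ is at most a constant times $\sum_u(Q/|u|)^2\ll Q^4$, where $u\in\ZZ^4$ is primitive of norm $O(Q)$. They come from $O(Q^{2d-4})$ pairs of paths.

For fixed $\te'$, the difference $\te$ of two solutions of \eqref{eqX} satisfies $\te q=z+O(1/L)$. Then $|z\wedge q|\ll Q/L$, so $z\wedge q=0$ for large $n$. As $q$ is primitive, $z\in\ZZ q$, and $\te$ is within $O(1/n)$ of an integer. Thus $I(q,q')\ll1/n$. This part contributes
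$$
O(Q^{2d-4}/n)=O(Q^{-1/2}Q^{2d}/n^2).
$$

For all other pairs, $q$ and $q'$ span a plane $V$. Let $Y$ be the covolume of $V\cap\ZZ^{\cA}$ in $V$. In \eqref{eqX} we have $|z\wedge q\wedge q'|\ll Q^2/L=Q^{-1/2}$, so $z\in V$ for large $n$. The map $(\te,\te')\mapsto\te q-\te'q'$ is a homomorphism onto the torus $V/(V\cap\ZZ^{\cA})$, and so it preserves Haar probability. Hence the set defined by \eqref{eqX} has measure $O(L^{-2}Y^{-1})$.

\emph{Step 4: $Y\geq Q^2/R$.} The index $r=|q\wedge q'|/Y$ of $\ZZ q+\ZZ q'$ in $V\cap\ZZ^{\cA}$ is at most $dC_0^2R$, so it divides $D$. Write $z=(aq-a'q')/r$ with $a,a'\in\ZZ$. Taking the exterior product of \eqref{eqX} with $q'$ gives
$$
|\te-a/r|\ll Q/(LY)\leq R/n .
$$
Therefore
$$
|1-\hat k(\te)|\leq2\pi\,\frac{\delta n}D\operatorname{dist}(D\te,\ZZ)\ll\delta R .
$$
So $I(q,q')\ll\delta R^2/n^2=1/(Rn^2)$, and this part contributes $O(R^{-1}Q^{2d}/n^2)$.

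\emph{Step 5: $Y<Q^2/R$.} Let $\bar Y$ be the covolume of the primitive lattice in the plane spanned by $\bar q$ and $\bar q'$. Both covolumes are norms of primitive Pl\"ucker vectors, so $\bar Y\leq Y$.

There are $O(2^{4j})$ primitive lattices of rank two in $\ZZ^4$ with covolume in $[2^j,2^{j+1})$. If one of them contains two independent vectors of norm $O(Q)$, then it contains $O(Q^2/2^j)$ vectors of that norm. So this part contributes at most a constant times
$$
\frac{Q^{2d-8}}{L^2}\sum_{1\leq2^j<Q^2/R}2^{4j}\Big(\frac{Q^2}{2^j}\Big)^2\frac1{2^j}\ll\frac{Q^{2d-2}}{RL^2}=\frac{Q^{2d}}{Rn^2}.
$$

Inserting the three bounds in \eqref{eqCS}, we obtain
$$
|\Sigma-\Sigma'|\ll\big(R^{-1}+Q^{-1/2}\big)^{1/2}\,n^{d-1}.
$$
Choose $R$ large in terms of $\PP(\ga_0)$, and then let $n$ be large. By \eqref{eqmain} we get $\Sigma\geq\Sigma'/2$, and the theorem is proved.
\end{proof}

\begin{thebibliography}{99}

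\bibitem{AGY} A. Avila, S. Gou\"ezel, J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006), 143--211.

\bibitem{AMY} A. Avila, C. Matheus, J.-C. Yoccoz, \emph{Zorich conjecture for hyperelliptic Rauzy--Veech groups}, arXiv:1606.01227.

\bibitem{BHV} V. Beresnevich, M. Hauke, S. Velani, \emph{Borel--Cantelli, zero-one laws and inhomogeneous Duffin--Schaeffer}, arXiv:2406.19198.

\bibitem{BK} J. Bourgain, A. Kontorovich, \emph{On Zaremba's conjecture}, Ann. of Math. 180 (2014), 137--196.

\bibitem{Ch1} J. Chaika, \emph{Homogeneous approximation for flows on translation surfaces}, arXiv:1110.6167.

\bibitem{Ch2} J. Chaika, \emph{Every ergodic transformation is disjoint from almost every interval exchange transformation}, Ann. of Math. 175 (2012), 237--253.

\bibitem{CC} J. Chaika, D. Constantine, \emph{Quantitative shrinking target properties for rotations and interval exchanges}, arXiv:1201.0941.

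\bibitem{DGZZ} V. Delecroix, \'E. Goujard, P. Zograf, A. Zorich, \emph{Contribution of one-cylinder square-tiled surfaces to Masur--Veech volumes}, with an appendix by P. Engel, arXiv:1903.10904.

\bibitem{DS} R. J. Duffin, A. C. Schaeffer, \emph{Khintchine's problem in metric Diophantine approximation}, Duke Math. J. 8 (1941), 243--255.

\bibitem{GR} R. Guti\'errez-Romo, \emph{Classification of Rauzy--Veech groups: proof of the Zorich conjecture}, arXiv:1706.04923.

\bibitem{KM} D. Koukoulopoulos, J. Maynard, \emph{On the Duffin--Schaeffer conjecture}, Ann. of Math. 192 (2020), 251--307.

\bibitem{Ma} L. Marchese, \emph{Khinchin theorem for interval exchange transformations}, arXiv:1003.5883; J. Mod. Dyn. 5 (2011), 123--183.

\bibitem{MTW} L. Marchese, R. Trevi\~no, S. Weil, \emph{Diophantine approximations for translation surfaces and planar resonant sets}, arXiv:1502.05007.

\bibitem{MN} T. Miernowski, A. Nogueira, \emph{Exactness of the Euclidean algorithm and of the Rauzy induction on the space of interval exchange transformations}, arXiv:1104.3980.

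\bibitem{Mi} M. Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008), 97--125.

\bibitem{Sch} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. 35 (1968), 327--339.

\bibitem{Va} J. D. Vaaler, \emph{On the metric theory of Diophantine approximation}, Pacific J. Math. 76 (1978), 527--539.

\bibitem{Ve} W. A. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982), 201--242.

\bibitem{Yo} J.-C. Yoccoz, \emph{Interval exchange maps and translation surfaces}, in Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc. 10 (2010), 1--69.

\end{thebibliography}

\end{document}
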